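\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,hyperref}
\newtheorem*{que}{Question}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Orga}{Organization}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\begin{document}
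\title{Solvable groups with large return probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated solvable group whose return probability is at least $\exp(-n^{1/3})$ has finite torsion-free rank. For torsion-free solvable groups, this bound is therefore equivalent to finite Pr\"ufer rank, as conjectured by Pittet and Saloff-Coste. We also compute the return probability of every finitely generated metabelian group, and we list all the behaviours that occur among finitely generated linear groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $S$. Let $\mu$ be the average of the Dirac mass at the identity and the uniform measure on $S$. The \emph{return probability} of $G$ is $p^G_{2n}=\mu^{(2n)}(1)$. We write $f\precsim g$ if $cf(Cn)\le g(n)$ for some constants $c,C>0$, and $f\sim g$ if moreover $g\precsim f$. Up to $\sim$, the return probability does not depend on $S$ and is shared by subgroups of finite index. It can only increase on passing to a quotient or a finitely generated subgroup \cite{PSC00}.

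Non-amenable groups have $p_{2n}\sim\exp(-n)$ \cite{Kes}. Virtually nilpotent groups have $p_{2n}\sim n^{-d/2}$, where $d$ is the degree of growth, and no other group has a polynomial lower bound \cite{VSC}. Exponential growth forces $p_{2n}\precsim\exp(-n^{1/3})$ \cite{HSC}. We call the return probability \emph{large} if $p_{2n}\succsim\exp(-n^{1/3})$. Jacoboni \cite{Jac} raised the following problem.

\begin{que}
Which finitely generated solvable groups have large return probability?
\end{que}

She proved that the metabelian ones are those of Krull dimension at most $1$. Groups of finite Pr\"ufer rank have large return probability, by Pittet and Saloff-Coste \cite{PSC03} in the virtually torsion-free case and by Kropholler and Lorensen \cite{KL} in general; see \cite{Tes} for other examples. Pittet and Saloff-Coste conjectured the converse for torsion-free solvable groups (\cite{SC04}; see also the introduction of \cite{LBMB}).

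A section isomorphic to $\Z\wr\Z$ rules out large return probability. Jacoboni and Kropholler \cite{JK} found such a section in every finitely generated solvable group that has infinite torsion-free rank and admits a Krull dimension. In general it need not exist \cite{JK}. Le Boudec and Matte Bon \cite{LBMB} even built torsion-free solvable groups of infinite rank whose finitely generated metabelian subgroups are all virtually abelian. Our main result needs no additional hypothesis.

\begin{ThmIntro}\label{thm-rank}
Let $G$ be a finitely generated solvable group. If $p^G_{2n}\succsim\exp(-n^{1/3})$, then $G$ has finite torsion-free rank.
\end{ThmIntro}

A torsion-free solvable group of finite torsion-free rank has finite Pr\"ufer rank \cite[Chapter 5]{LR}. Together with \cite{PSC03}, this proves the conjecture.

\begin{CorIntro}
Let $G$ be a finitely generated, virtually torsion-free solvable group. Then
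\[
G\text{ has finite Pr\"ufer rank}\quad\Longleftrightarrow\quad p^G_{2n}\succsim\exp(-n^{1/3}).
\]
\end{CorIntro}

For metabelian groups we determine the return probability in every dimension. If such a group is not virtually abelian, its Krull dimension is that of the $\Z G_{ab}$-module $[G,G]$. This is the largest dimension of $\Z G_{ab}/\PP$, where $\PP$ is an associated prime of the module. Call a prime $\PP$ of dimension $k$ \emph{cyclotomic} if $\Z G_{ab}/\PP$ has characteristic zero and the image of $G_{ab}$ in its group of units has rank $k-1$.

\begin{ThmIntro}\label{thm-meta}
Let $G$ be a finitely generated metabelian group of Krull dimension $k$ that is not virtually nilpotent. If every $k$-dimensional associated prime of $[G,G]$ is cyclotomic, then $k\ge2$ and
\[
p^G_{2n}\sim\exp\bigl(-n^{\frac{k-1}{k+1}}(\log n)^{\frac2{k+1}}\bigr).
\]
Otherwise, $p^G_{2n}\sim\exp(-n^{\frac k{k+2}})$.
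\end{ThmIntro}

Thus $\Z\wr\Z$ and Baumslag's group $\Z[X^{\pm1},(1+X)^{-1}]\rtimes\Z^2$ both have dimension $2$, but the second has return probability $\exp(-n^{1/2})$. Wreath products \cite{PSC02,Ers}, abelian-by-cyclic groups \cite{PSCa} and free metabelian groups \cite{SCZ} were already understood. Upper bounds in terms of the dimension, and the lower bound when $[G,G]$ is torsion, are in \cite{Jac}. What is new in Theorem~\ref{thm-meta} concerns characteristic zero.

\begin{ThmIntro}\label{thm-linear}
Let $G$ be a finitely generated subgroup of $\GL_\ell(R)$, where $R$ is a commutative ring. Then $p^G_{2n}$ is equivalent to one of
\[
n^{-d/2},\qquad \exp\bigl(-n^{\frac k{k+2}}\bigr),\qquad \exp\bigl(-n^{\frac k{k+2}}(\log n)^{\frac2{k+2}}\bigr),\qquad \exp(-n),
\]
where $d\ge0$ and $k\ge1$ are integers.
\end{ThmIntro}

All of these occur, for $\Z^d$, $(\Z/2\Z)\wr\Z^k$, $\Z\wr\Z^k$ and free groups. The proof reads off the behaviour from finitely many explicit modules. It is in the spirit of the reduction to metabelian blocks used by Erschler and Frisch \cite{EF} for the Poisson boundary.

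We do not answer the Question for solvable groups with arbitrary torsion. Theorem~\ref{thm-rank} reduces it to extensions of a locally finite group by a group of finite Pr\"ufer rank. No list like that of Theorem~\ref{thm-linear} exists there, since Erschler and Zheng \cite{EZ} obtain a continuum of behaviours among nilpotent-by-cyclic groups.

All our upper bounds come from short elements whose subset sums are distinct in an abelian section. For Theorem~\ref{thm-rank}, the model is $D_\infty\wr(\Z/n\Z)$ with its two involutive generators placed far apart, as in the constructions of Brieussel and Zheng \cite{BZ}. Its shortest translation has length of order $n$, but exponentially many translations have length $O(n)$. We show that a counterexample would have to contain such a configuration.

\begin{Orga}
Section \ref{sec-modules} relates the growth of a module to its associated primes. Section \ref{sec-prelim} gives the two criteria that we use to bound return probabilities. Theorems \ref{thm-meta} and \ref{thm-linear} are proved in Section \ref{sec-linear}. Theorem \ref{thm-rank} is proved in Section \ref{sec-solvable}, which uses nothing from the earlier sections except Corollary \ref{cor-delta}. Throughout, $|g|$ is the word length and $B(m)$ is the ball of radius $m$.
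\end{Orga}

\section{Krull dimension and growth of modules}\label{sec-modules}

\subsection{Dissociated families}
A finite family in an abelian group is \emph{dissociated} if its subfamilies have pairwise distinct sums. Equivalently, it satisfies no nontrivial relation with coefficients in $\{0,\pm1\}$.

\begin{lem}\label{lem-extract}
Given $c,C>0$, there is $c'>0$ with the following property. If the sums $\sum_{i\in I}n_ix_i$ with integers $|n_i|\le C$ take at least $e^{c|I|}$ values, then $(x_i)_{i\in I}$ has a dissociated subfamily of size at least $c'|I|$.
\end{lem}

\begin{proof}
We may take $C\in\N$ and, after a translation, $0\le n_i\le2C$. Order $\N^I$ by total degree and then lexicographically. Call a vector \emph{standard} if it is the least one giving its sum. The order is compatible with addition, so a vector lying coordinatewise below a standard one is standard.

There are at least $e^{c|I|}$ standard vectors of degree at most $2C|I|$. At most $\sum_{j\le c'|I|}\binom{|I|}j\binom{2C|I|}j$ of them have support of size at most $c'|I|$, and this is less than $e^{c|I|}$ for small $c'$. So some standard vector has a larger support. The indicator functions of the subsets of this support are standard, hence give distinct sums.
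\end{proof}

\subsection{The type of a module}
Let $\RR=\Z[X_1^{\pm1},\dots,X_r^{\pm1}]$. For $q\in\Z^r$, write $X^q$ for the corresponding monomial and $|q|$ for the $\ell^1$-norm. Let $\PP$ be a prime ideal, and let $d$ be the transcendence degree of $\RR/\PP$ over its prime ring. The Krull dimension $k$ of $\RR/\PP$ is $d$ in positive characteristic and $d+1$ in characteristic zero. The monomials form a subgroup of $(\RR/\PP)^\times$ of rank at least $d$. As above, $\PP$ is \emph{cyclotomic} if the characteristic is zero and this rank equals $d$.

\begin{defn}
The \emph{type} of $\PP$ is the function $\phi_\PP(m)=m^{k-1}\log m$ if $\PP$ is cyclotomic, and $\phi_\PP(m)=m^k$ otherwise. The type $\phi_M$ of a finitely generated $\RR$-module $M$ is the fastest growing type of an associated prime, with $\phi_M=1$ if $M=0$.
\end{defn}

\begin{prop}\label{prop-upper}
Let $E\subset M$ be finite and let $C>0$. The sums of at most $m^C$ terms $\pm X^qx$, with $x\in E$ and $|q|\le m$, take $\exp(O(\phi_M(m)))$ values.
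\end{prop}

\begin{proof}
By primary decomposition we may assume that $M$ has a single associated prime $\PP$. Then $\PP^aM=0$ for some $a$, and elements outside $\PP$ act injectively. Choose a transcendence basis $z=(z_1,\dots,z_d)$ of $\RR/\PP$ among the $X_i$.

Inverting $\Z[z]\setminus\PP$ turns $\RR/\PP$ into a finite extension of $\Q(z)$ or $\mathbb F_p(z)$. It therefore turns $M$ into a finitely generated module over the localization of $\Z[z]$. After enlarging $E$, we find $h\in\Z[z]\setminus\PP$ with $hX_i^{\pm1}E\subset\sum_{x\in E}\Z[z]x$ for all $i$. If $y$ is one of the sums to be counted, then $h^my$ is a combination of $E$ by polynomials in $z$ of degree $O(m)$, with coefficients of size $e^{O(m)}$. This leaves $\exp(O(m^{d+1}))$ possibilities for $y$. In characteristic $p$ the coefficients matter only modulo $p^a$, which leaves $\exp(O(m^d))$.

Finally, suppose that $\PP$ is cyclotomic. The $z_i$ and the monomials congruent to $1$ modulo $\PP$ generate a subgroup of finite index in $\Z^r$. The latter monomials act unipotently on $M$. By the binomial formula, $y$ is a combination of a fixed finite set by Laurent polynomials in $z$ of degree $O(m)$, with coefficients of size $m^{O(1)}$. This leaves $\exp(O(m^d\log m))$ possibilities.
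\end{proof}

The next statement is a combinatorial form of the relation between Mahler measure and entropy found by Lind, Schmidt and Ward \cite{LSW}. Stronger independence properties, for particular classes of polynomials, are studied in \cite{EFR,LS}.

\begin{prop}\label{prop-lower}
If $\PP$ has dimension $k\ge1$ and is not cyclotomic, then $\RR/\PP$ contains a dissociated family of at least $cm^k$ monomials $X^q$ with $|q|=O(m)$.
\end{prop}

\begin{proof}
In positive characteristic, take monomials in a transcendence basis $z$ chosen as above. In characteristic zero, choose also a monomial $z_k$ multiplicatively independent of $z_1,\dots,z_{k-1}$. By Gauss's lemma, the relations between $z_1,\dots,z_k$ form a principal ideal $(f)$, with $f$ an irreducible integer polynomial divisible by no variable.

Let $\mathsf M(f)$ be the Mahler measure, that is, the geometric mean of $|f|$ on the unit torus. By Boyd's extension of Kronecker's theorem \cite{Boy}, $\mathsf M(f)>1$ unless $f$ is, up to a unit, a cyclotomic polynomial evaluated at a monomial. Multiplicative independence excludes this case.

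Put $Q=[0,m)^k\cap\Z^k$ and $Q'=\prod_i[0,m+\deg_if)\cap\Z^k$. View $\R^Q$ and $\R^{Q'}$ as spaces of polynomials. The elements of $(f)$ in $\Z^{Q'}$ form the lattice $\Lambda=f\Z^Q$ in $W=f\R^Q$. If a real polynomial $g$ has lexicographically leading coefficient $1$, then
\[
\|gf\|_2\ge\mathsf M(g)\mathsf M(f)\ge\mathsf M(f).
\]
Gram--Schmidt orthogonalization therefore gives $\operatorname{vol}(W/\Lambda)\ge\mathsf M(f)^{|Q|}$.

Map $x\in W/\Lambda$ to $\lfloor x\rfloor\bmod\Lambda$, rounding coordinatewise. Each fibre is the image of the intersection of $W$ with a unit cube. By the Cauchy--Binet formula, it has volume at most $\binom{|Q'|}{|Q|}^{1/2}=e^{o(m^k)}$. So the map takes at least $e^{cm^k}$ values. Choosing $x\in f\cdot[0,1)^Q$ shows that each value is represented by a polynomial with bounded coefficients. Lemma \ref{lem-extract} concludes.
\end{proof}

\subsection{Recurrent maps}
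Let $R$ be a commutative ring. A map $F$ from $\Z^r$ to an $R$-module is \emph{recurrent} if $F(q)=\lambda(T_1^{q_1}\cdots T_r^{q_r}v)$, where the $T_i$ are commuting automorphisms of a free $R$-module of finite rank and $\lambda$ is linear. Sums and bilinear products of recurrent maps are recurrent. The ring $\RR$ acts on maps by translating the argument, and we put $\phi_F=\phi_{\RR F}$.

\begin{lem}\label{lem-rec}
Let $F$ be recurrent, and consider its values $F(q)$ with $|q|=O(m)$.
\begin{enumerate}
\item Signed sums of $m^{O(1)}$ of them take $\exp(O(\phi_F(m)))$ values.
\item If $\phi_F=m^k$ with $k\ge1$, they contain a dissociated family of size at least $cm^k$.
\item If $\phi_F=m^k\log m$, they generate a group of torsion-free rank at least $cm^k$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply Proposition \ref{prop-upper} to $\RR F$ and evaluate at $0$. By the Cayley--Hamilton theorem, evaluation on a fixed finite box $E\subset\Z^r$ is injective on $\RR F$. Also, $\RR F$ maps onto $\RR/\PP$ for every associated prime $\PP$.

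In case (2), Proposition \ref{prop-lower} gives $L=\lfloor cm^k\rfloor$ dissociated translates of $F$. At some point of $E$, their subset sums take at least $2^{L/|E|}$ values, and Lemma \ref{lem-extract} applies. In case (3), monomials in a transcendence basis give $m^k$ translates that are independent over $\Z$. At some point of $E$, their values have rank at least $m^k/|E|$.
\end{proof}

\section{Preliminaries on the return probability}\label{sec-prelim}

For a type $\phi\ge m$, put $\Psi_\phi(n)=\exp(-\phi(m))$, where $m^2\phi(m)=n$. The types $m^k$ and $m^k\log m$ give the two middle functions of Theorem \ref{thm-linear}.

\subsection{Upper bounds via dissociated families}
The following is a variant of the isoperimetric inequalities for product subgroups in \cite{EZ}. Its proof uses the trace comparison of \cite{PSC00}.

\begin{prop}\label{prop-crit}
Let $g_1,\dots,g_L\in B(m)$. Let $x_1,\dots,x_L$ be a dissociated family in an abelian group, and let $\mathcal E$ be a finite subset of that group. Assume that every relation $g_{i_1}^{\eta_1}\cdots g_{i_h}^{\eta_h}=1$, with $h\le4L$ and $\eta_j=\pm1$, implies $\sum_j\eta_jx_{i_j}\in\mathcal E$. Then
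\[
p^G_{2n}\le(1+|\mathcal E|)e^{-L/3}\qquad\text{for } n\ge Cm^2L,
\]
where $C$ depends only on $|S|$.
\end{prop}

\begin{proof}
Work in the regular representation, with its usual trace. Put $\mathcal L=1-\mu$ and $\mathcal L'=\frac14\sum_i(2-g_i-g_i^{-1})$. Since $\|f-g_if\|\le m\max_{s\in S}\|f-sf\|$, we have $\mathcal L'\le Cm^2L\,\mathcal L$. The map $A\mapsto\tr e^{-A}$ is decreasing on self-adjoint operators, as one sees by differentiating along a segment. As $0\le\mathcal L\le1$, we get
\[
p_{2n}\le\tr e^{-2n\mathcal L}\le\tr e^{-\mathcal L'}.
\]

The last trace is the return probability at time $1$ of the following walk. Each index $i$ rings at rate $1$, and the walk is then multiplied by $g_i^{\eta\epsilon}$, with $\eta\in\{\pm1\}$ and $\epsilon\in\{0,1\}$ uniform. More than $4L$ rings occur with probability at most $e^{-L}$.

Condition on everything except one bit $\epsilon$ for each of the $L'$ indices that ring. The corresponding sum $\sum\eta\epsilon x_i$ is then uniform on $2^{L'}$ values. So it lies in $\mathcal E$ with probability at most $|\mathcal E|2^{-L'}$. Finally, $\mathbb E\,2^{-L'}=((1+e^{-1})/2)^L\le e^{-L/3}$.
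\end{proof}

Let $\delta_G(m)$ be the largest size of a family in $B(m)$ whose image is dissociated under some homomorphism from a subgroup containing it to an abelian group. The property $\delta_G(m)=O(m)$ passes to quotients and to finitely generated subgroups. Taking $\mathcal E=\{0\}$ gives the following.

\begin{cor}\label{cor-delta}
If $\delta_G(m)\ge c\phi(m)$ for a type $\phi\ge m$, then $p^G_{2n}\precsim\Psi_\phi(n)$. If $G$ has large return probability, then $\delta_G(m)=O(m)$.
\end{cor}

\begin{proof}
The first claim is immediate. For the second, take $L=\delta_G(m)$ and $n=\lceil Cm^2L\rceil$. Then $L=O((m^2L)^{1/3})$.
\end{proof}

\subsection{Lower bounds via F\o lner couples}\label{ssec-couples}
Suppose that $G/N=\Z^d$. Lift a basis to $t_1,\dots,t_d$ and put $s(q)=t_1^{q_1}\cdots t_d^{q_d}$. For $x\in S$ with image $\bar x\in\Z^d$, put
\[
u_x(q)=s(q)\,x\,s(q+\bar x)^{-1}\in N.
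\]
Let $\kappa\ge1$ be an integer bounding the coordinates of all the $\bar x$. Let $U_m$ consist of $1$ and the elements $u_x(q)$ with $q\in[0,3\kappa m]^d$. Sorting the letters of a word gives a finite set $A_0\subset N$ with the following property:
\begin{equation}\label{eq-sort}
\begin{gathered}
\text{each element of $N\cap B(m)$ is a product of $O(m^2)$ conjugates}\\
\text{$gag^{-1}$, with $a\in A_0$ and $|g|=O(m)$.}
\end{gathered}
\end{equation}

\begin{prop}\label{prop-couples}
Let $\phi$ be a type such that $\log|U_m^{m^C}|=O(\phi(m))$ for every $C\in\N$. If $\phi\ge m$, then $p^G_{2n}\succsim\Psi_\phi(n)$. Otherwise, $G$ is virtually nilpotent.
\end{prop}

\begin{proof}
Choose $C$ with $\phi(m)=o(m^{C-1})$. For large $m$, some $j\le m^C-m$ satisfies $|U_m^{j+m}|\le2|U_m^j|$. The sets
\[
\Omega'=U_m^j\,s([\kappa m,2\kappa m]^d),\qquad \Omega=U_m^{j+m}\,s([0,3\kappa m]^d)
\]
satisfy $\Omega'B(m)\subset\Omega$ and $|\Omega|=O(|\Omega'|)$. They form a F\o lner couple in the sense of \cite{CGP}. The function $f=\max(0,m-\operatorname{dist}(\cdot,\Omega'))$ is supported in $\Omega$ and has Rayleigh quotient $O(m^{-2})$. Hence
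\[
|\Omega|\,p_{2n}\ge\langle\mu^{(2n)}f,f\rangle/\|f\|_2^2\ge\exp(-O(n/m^2)).
\]
If $\phi\ge m$, take $m^2\phi(m)$ of order $n$. Otherwise take $m$ of order $\sqrt n$, which gives a polynomial lower bound.
\end{proof}

\section{Metabelian and linear groups}\label{sec-linear}

\subsection{Proof of Theorem \ref{thm-meta}}
View $M=[G,G]$ as an $\RR$-module through a surjection $\Z^r\to G_{ab}$. Its type $\phi$ is $m^{k-1}\log m$ in the first case of the theorem and $m^k$ in the second.

Choose a subgroup of finite index that contains $M$ and has free abelian quotient by $M$. By \eqref{eq-sort} and Proposition \ref{prop-upper}, Proposition \ref{prop-couples} applies to it with $N=M$. So $\phi\ge m$ and $p_{2n}\succsim\Psi_\phi(n)$.

Conversely, choose $a\in M$ whose annihilator $\PP$ is a prime of type $\phi$. If $|q|=O(m)$ and $2^i\le m$, then $X^q(2^ia)$ has length $O(m)$. If $\PP$ is not cyclotomic, Proposition \ref{prop-lower} gives $\delta_G(m)\ge cm^k$. If it is, let $X^q$ run over monomials in a transcendence basis. The elements $X^q(2^ia)$ are then dissociated, so $\delta_G(m)\ge cm^{k-1}\log m$. Corollary \ref{cor-delta} concludes. \qed

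\subsection{Proof of Theorem \ref{thm-linear}}
We may assume that $G$ is amenable and that $R$ is finitely generated. If the integer $h\ge1$ kills the additive torsion of $R$, then $R$ embeds in $(R\otimes\Q)\times R/hR$. So $G$ is a subdirect product of two groups $G_0,G_1$, linear over these two rings, and
\[
p^{G_0}_{2n}p^{G_1}_{2n}\precsim p^G_{2n}\precsim\min(p^{G_0}_{2n},p^{G_1}_{2n}).
\]
The list in the theorem is totally ordered, and each non-polynomial member is equivalent to its square. It is therefore enough to treat Noetherian $\Q$-algebras and Noetherian rings of positive characteristic.

Modulo its nilradical, which is nilpotent, $R$ embeds in a finite product of algebraically closed fields. By the Tits alternative and the Lie--Kolchin--Mal'cev theorem \cite{Weh}, a subgroup of finite index of $G$ is triangularizable over each of them. Let $N$ be its derived subgroup. Passing to a further subgroup of finite index containing $N$, we may assume that $G/N=\Z^d$.

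The ideal $\nn$ generated by $N-1$ in the $R$-span of $G$ is nilpotent, say $\nn^{\nu+1}=0$. Put $N_l=N\cap(1+\nn^l)$. Then $[N,N_l]\subset N_{l+1}$, and $y\mapsto y-1$ embeds $N_l/N_{l+1}$ in $\nn^l/\nn^{l+1}$. The matrix-valued maps $u_x$ of \S\ref{ssec-couples} are recurrent. In each of the two cases we find a type $\phi$ such that $p_{2n}\sim\Psi_\phi(n)$ if $\phi\ge m$, and $G$ is virtually nilpotent otherwise.

\subsubsection{When $R$ is a $\Q$-algebra}
Consider the finitely many recurrent maps
\[
F(q_1,\dots,q_i)=[\log u_{x_1}(q_1),[\log u_{x_2}(q_2),\dots,\log u_{x_i}(q_i)]\dots],\qquad 1\le i\le\nu .
\]
Call $i$ the degree of $F$, and let $\phi$ be the largest of the types $\phi_F$. By the Baker--Campbell--Hausdorff formula, a fixed multiple of the logarithm of an element of $U_m^j$ is a signed sum of $O(j^\nu)$ values of these maps. So Lemma \ref{lem-rec}(1) gives the hypothesis of Proposition \ref{prop-couples}. It remains to prove the upper bound when $\phi\ge m$.

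Suppose that $\phi=m^k$. Choose $F$ of type $\phi$ whose degree $i$ is maximal. By Lemma \ref{lem-rec}(2), there are $L=\lfloor cm^k\rfloor$ dissociated values $x_1,\dots,x_L$ of $F$ at arguments of size $O(m)$. Let $g_1,\dots,g_L$ be the corresponding iterated group commutators. They have length $O(m)$.

The logarithm of a product $\prod g_{i_j}^{\eta_j}$ of at most $4L$ factors is $\sum\eta_jx_{i_j}$ plus an error. A fixed multiple of this error is a signed sum of $m^{O(1)}$ values of maps of degree greater than $i$. These maps have smaller type, so the errors range over a set of size $\exp(o(m^k))$. Proposition \ref{prop-crit} gives $p_{2n}\precsim\Psi_\phi(n)$.

Suppose that $\phi=m^k\log m$. Let $H$ be generated by the conjugates $gag^{-1}$ with $a\in A_0$ and $|g|\le Cm$, where $C$ is large. The rational span of $\log H$ is a Lie algebra whose dimension is the Hirsch length of $H$. By \eqref{eq-sort} and Lemma \ref{lem-rec}(3), this dimension is at least $cm^k$.

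Some lower central factor of $H$ therefore contains $c'm^k$ independent iterated commutators of the given generators. Replacing the first $a$ in such a commutator by $a^{2^j}$ multiplies its class by $2^j$. For $2^j\le m$ the length is still $O(m)$. Hence $\delta_G(m)\ge c''m^k\log m$, and Corollary \ref{cor-delta} applies.

\subsubsection{When $R$ has positive characteristic}
Now $N$ is locally finite. We define finite sets $\mathcal W_l$ of recurrent maps with values in $N_l$, starting from $\mathcal W_1=\{u_x:x\in S\}$.

For $w\in\mathcal W_l$, let $\bar w=w-1\bmod\nn^{l+1}$. Let $I_w$ be the annihilator of $\bar w$ in the ordinary polynomial ring. Choose finitely many $P\in I_w$ whose leading forms generate the ideal of leading forms of $I_w$. The elements of $I_w$ of degree at most $D$ are then integer combinations of the $X^qP$ of degree at most $D$. Let $\mathcal W_{l+1}$ consist of the maps
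\[
(q,q')\mapsto[w(q),w'(q')]\qquad\text{and}\qquad q\mapsto\prod_vw(q+v)^{P_v}.
\]
Here $w\in\mathcal W_l$, $w'\in\mathcal W_1\cup\dots\cup\mathcal W_l$, and $P=\sum P_vX^v$ is one of the chosen polynomials; the product is taken in a fixed order. Let $\phi=m^k$ be the largest type of a map $\bar w$ with $l\le\nu$.

Each $w(q)$ has length $O(1+|q|)$. So if $k\ge1$, Lemma \ref{lem-rec}(2) gives $\delta_G(m)\ge cm^k$.

Conversely, let $K_l$ be generated by the $w(q)$ with $w\in\mathcal W_i$, $i\ge l$, $q\ge0$ and $|q|\le2^im$. The commutator maps show that $K_{l+1}$ is normal in the finite group $K_1$ and that $K_l/K_{l+1}$ is abelian. For $w\in\mathcal W_l$, consider the homomorphism $X^q\mapsto w(q)$ from polynomials of degree at most $2^lm$ to $K_l/K_{l+1}$. The maps of the second kind show that it vanishes on $I_w$. As $\RR\bar w$ has finite exponent, Proposition \ref{prop-upper} bounds its image by $\exp(O(m^k))$.

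These images generate $K_l/K_{l+1}$, and $K_{\nu+1}=1$. Hence $\log|K_1|=O(m^k)$, and so $\log|\langle U_m\rangle|=O(m^k)$. Proposition \ref{prop-couples} and Corollary \ref{cor-delta} complete the proof. \qed

\section{Solvable groups and torsion-free rank}\label{sec-solvable}

In this section the objects depend on an index that tends to infinity and that we omit. The word \emph{bounded} and the symbols $o$ and $O$ refer to this index, and \emph{fixed} means independent of it. We pass to subsequences freely. Thus a positive quantity either is bounded or tends to infinity, and anything with finitely many possible values is fixed.

\subsection{Actions of linear diameter}
Let a group $\Gamma$, with a finite symmetric generating set, act transitively on a finite set $X$. Let $d=\diam X$ be the diameter of the Schreier graph. We equip a point stabilizer with the generating set formed by its elements of length at most $3d+1$. An element of the stabilizer that has length $\ell$ in $\Gamma$ is a product of $\lceil\ell/(d+1)\rceil$ such generators, as one sees by cutting a loop into pieces.

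Call a sequence of actions \emph{thin} if $|X|\to\infty$ and $\diam X\ge c|X|$ for a fixed $c>0$. We use two observations.

\smallskip
(T1) If $X\to X'$ is equivariant with fibre $O$ and $d'=\diam X'$, then
\[
\diam X\le2d'+(3d'+1)\diam O.
\]
So a quotient or a fibre of a thin action is thin, provided its size tends to infinity.

\smallskip
(T2) Suppose that $\Gamma$ is solvable of bounded derived length and that $|X|\to\infty$. For some $i$, the set $X/\Gamma^{(i)}$ is bounded and $X'=X/\Gamma^{(i+1)}$ is not. On each of its orbits $B\subset X'$, the group $\Gamma^{(i)}$ induces a regular abelian group, with which we identify $B$. The stabilizer of $B$ acts on it by affine maps. Since $|\operatorname{Aut}B|\le|B|^{\log_2|B|}$, the image of $\Gamma$ in $\Sym(X')$ has order $\exp(O(\log^2|X'|))$.

\smallskip
We write $\|\cdot\|$ for the distance to $0$ in $\R/\Z$ or in $\Z/q\Z$.

\begin{lem}\label{lem-char}
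Let $\mathcal T$ be a symmetric generating set of a nontrivial finite abelian group $B$, giving diameter at least $|B|/\kappa$. Then some nonzero character $\chi:B\to\R/\Z$ satisfies $\|\chi(b)\|\le C\kappa^2/|B|$ for all $b\in\mathcal T$, where $C$ is absolute.
\end{lem}

\begin{proof}
The unit balls around every third vertex of a geodesic are disjoint, so $|\mathcal T|\le3\kappa$. The distance to $0$ is a $1$-Lipschitz function of variance at least $|B|^2/(12\kappa^3)$. Plancherel's formula gives $\chi\ne0$ with $\sum_{b\in\mathcal T}\|\chi(b)\|^2=O(|\mathcal T|\kappa^3/|B|^2)$.
\end{proof}

\begin{prop}\label{prop-thin}
Consider thin actions of solvable groups $\Gamma$ of bounded derived length, with generating sets of arbitrary size. There are subgroups $\Gamma_0$ of bounded index, integers $q\to\infty$, and surjective homomorphisms $\psi:\Gamma_0\to\Z/q\Z$ such that $\|\psi(g)\|=O(|g|)$. Moreover, some $\Gamma_0$-orbit in $X$ maps equivariantly onto $\Z/q\Z$.
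\end{prop}

\begin{proof}
Take $i$, $X'$ and $B$ as in (T2), and replace $\Gamma$ by its image in $\Sym(X')$. Chains of subgroups of $\Gamma$ then have length at most $\lambda$, where $\lambda$ is an integer of order $\log^2|B|$. So the normal closure of a set is generated by its conjugates under the ball of radius $\lambda$. By induction along the derived series, $\Gamma^{(i)}$ is generated by elements of length $O(\lambda)$.

Let $\Gamma_1$ be the stabilizer of $B$. It has bounded index, and its action on $B$ is thin by (T1). Let $\mathcal T_r$ be the set of translations of $B$ induced by elements of length at most $r$ in $\Gamma_1$. Choose $r=O(\lambda)$ such that $\mathcal T_r$ generates $B$. The set $\mathcal T_{r+2\lambda}$ gives $B$ diameter at least $c|B|/\lambda$. So Lemma \ref{lem-char} yields $\chi\ne0$ with $\|\chi\|=O(\lambda^2/|B|)$ on this set.

Let $g$ be a generator of $\Gamma_1$, and put $\chi_j(b)=\chi(g^jbg^{-j})$ for $|j|\le\lambda$. On $\mathcal T_r$ we can write $\chi_j=v_j/|B|$, where $v_j$ is a nonzero integer vector with entries $O(\lambda^2)$. The vectors $v_0$ and $v_1$ are collinear. Otherwise the characters $a\chi_0+a'\chi_1$ with $0\le a,a'\le|B|^{2/3}$ would be distinct, and there are more than $|B|$ of them.

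Thus $av_1=a'v_0$ for coprime integers $a,a'$ of size $O(\lambda^2)$. Conjugation gives $a\chi_{j+1}=a'\chi_j$. Hence $av_{j+1}=a'v_j$, since both sides have entries $o(|B|)$. It follows that $a^\lambda$ and $a'^\lambda$ divide $v_0$. So $|a|=|a'|=1$, that is, $\chi_1=\pm\chi$.

Therefore $\Gamma_1$ acts on $B/\ker\chi\cong\Z/q_1\Z$ by maps $x\mapsto\pm x+b$. We have $q_1\to\infty$, because $\chi$ is nonzero and tends to $0$ on $\mathcal T_r$. Let $\Gamma_0$ be the subgroup, of index at most $2$, that acts by translations. Its action on $\Z/q_1\Z$ is transitive and thin. Lemma \ref{lem-char}, with $\kappa$ bounded, gives a nonzero character $\chi'$ of $\Z/q_1\Z$ that is $O(1/q_1)$ on the generators of $\Gamma_0$. Its order $q$ satisfies $cq_1\le q\le q_1$, and $\psi=q\chi'$, with values in $\Z/q\Z$, has the required properties.
\end{proof}

\subsection{Affine actions of large dimension}
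An affine map acts on linear forms through its linear part. An abelian group of affine maps of a finite-dimensional complex space that fixes no nonzero linear form has a unique fixed point. Indeed, on each generalized weight space, one of its elements does not have the eigenvalue $1$.

\begin{lem}\label{lem-desert}
Let $G$ be a fixed finitely generated solvable group with $\delta_G(m)=O(m)$. Let it act affinely on finite-dimensional complex spaces $V$, with irreducible linear part and without fixed point. Assume that the conjugates of any nontrivial translation in the image of $G$ span a $\Q$-space of dimension at least $\Delta$, where $\Delta\to\infty$. Let $u_0$ be a fixed element acting nontrivially.

Then the normal closure of $u_0$ contains an element $u$ of length $o(\Delta)$, with nontrivial linear part, such that
\[
H_r=\langle gug^{-1}:g\in B(r)\rangle
\]
fixes a nonzero linear form for all $r\le c\Delta$, with $c>0$ fixed. In particular, $\dim V\ge c\Delta$.
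\end{lem}

\begin{proof}
Let $\tau$ act as a nontrivial translation. The $\Q$-span of its conjugates under $B(r)$ grows strictly with $r$ until it is invariant. So $\Delta$ conjugates $g\tau g^{-1}$ with $g\in B(\Delta)$ are independent. The corresponding elements $g\tau^{2^i}g^{-1}$ with $2^i|\tau|\le\Delta$ are dissociated and lie in $B(3\Delta)$. Since $\delta_G(3\Delta)=O(\Delta)$, we get $|\tau|\ge c_0\Delta$.

Now work in the image of $G$. As long as $u_i$ fails to commute with some $gu_ig^{-1}$ with $|g|=o(\Delta)$, let $u_{i+1}$ be their commutator. By solvability this stops after boundedly many steps. We obtain $u\ne1$ of length $o(\Delta)$ such that $H_{r+1}$ is abelian for all $r\le c\Delta$. By the first paragraph, $u$ is not a translation.

Suppose that such an $H_r$ fixes no nonzero form. Its unique fixed point is then fixed by the abelian group $H_{r+1}$, hence by $sH_rs^{-1}$ for each $s\in S$. By uniqueness it is fixed by $G$, a contradiction. Finally, the spaces of forms fixed by the $H_r$ decrease strictly until they vanish, which gives $\dim V\ge c\Delta$.
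\end{proof}

\begin{lem}\label{lem-imprim}
In Lemma \ref{lem-desert}, assume that $\Delta\ge\dim V$. Then $V=\bigoplus_{x\in X}V_x$, where the summands have bounded dimension and are permuted by a thin action of $G$ on $X$.
\end{lem}

\begin{proof}
Put $D=\dim V$. Decompose the dual as $\bigoplus_{x\in X}E_x$, with $G$ transitive on $X$ and the stabilizer $G_x$ primitive on $E_x$. Put $a=\dim E_x$. Modulo scalars, a primitive solvable subgroup of $\GL_a(\C)$ has a self-centralizing abelian normal subgroup of order at most $a^2$ \cite[\S\S19--20]{Sup}. So the projective image of $G_x$ has order $\exp(O(\log^22a))$.

Let $M$ be the normal closure of $u$; it fixes no nonzero form. Let $Y=X/M$ and $d=\diam Y$. For $y\in Y$ put $E_y=\bigoplus_{x\in y}E_x$. Choose $y$ such that $H_r$ fixes a nonzero element of $E_y$ for $r=\lfloor cD\rfloor$. Let $M_j$ be generated by the conjugates of $H_d$ under words of length at most $j$ in the generators of $G_y$. Then $M_j\subset H_{(j+1)(3d+1)}$ and $\bigcup_jM_j=M$.

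Let $K\subset M$ be normal in $G_y$, with $[M:K]\le2^\lambda$. The groups $M_jK$ increase strictly until they equal $M$, so $M_\lambda K=M$. Likewise, the fixed spaces $E_y^{M_j}$ decrease strictly until they vanish. If their dimensions take at most $\lambda'$ nonzero values for $j\ge\lambda$, we conclude that
\begin{equation}\label{eq-chain}
cD\le(\lambda+\lambda'+1)(3d+1).
\end{equation}

Suppose first that $|y|\to\infty$. Apply (T2) to the action of $M$ on $y$. We get a quotient set of size $\kappa\to\infty$, and we let $K$ be the kernel of the action on it. Then $\lambda=O(\log^2\kappa)$. For $j\ge\lambda$, all orbits of $M_j$ on $y$ have size at least $\kappa$, so $\lambda'\le\dim E_y/\kappa$. As $d<D/\dim E_y\le D/\kappa$, the right side of \eqref{eq-chain} is $o(D)$. This is impossible.

So $|y|$ is bounded. Let $K$ consist of the elements of $M$ that preserve each $E_x$, $x\in y$, and act on it as a scalar. Then $\lambda=O(\log^22a)$. For $j\ge\lambda$, the group $M_j$ is transitive on $y$, and $M_j\cap G_x$ agrees with $M\cap G_x$ on $E_x$ up to scalars. By primitivity and Clifford's theorem, $E_x$ is isotypic for $M\cap G_x$, hence for $M_j\cap G_x$. Therefore $E_y^{M_j}$ has dimension $0$ or $a$, and $\lambda'\le1$.

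Now \eqref{eq-chain} gives $a|X|=O((d+1)\log^22a)$, while $d\le\diam X<|X|$. So $a$ is bounded and $X$ is thin.
\end{proof}

\subsection{Producing many translations}
The next lemma combines the counting argument for trees of Pach, Solymosi and Tardos \cite{PST} with the random construction of dissociated subsets of a cube in \cite{LY}.

\begin{lem}\label{lem-cube}
Let $\sigma:\{0,1\}^J\to\C^J$ be such that $\sigma_i(\epsilon)$ depends only on $\epsilon_i,\dots,\epsilon_J$. Call $i$ \emph{active} at $\epsilon$ if flipping $\epsilon_i$ changes $\sigma_i$. Suppose that at least $\beta J$ indices are active on average, where $\beta>0$. If $J$ is large in terms of $\beta$, then the image of $\sigma$ contains a dissociated family of size at least $c(\beta)J\log J$.
\end{lem}

\begin{proof}
Choose the bits in decreasing order of index. Call a set $I$ \emph{good} if there is a rule for choosing each bit outside $I$, from the bits already chosen, that makes every $i\in I$ active whatever the bits in $I$ are.

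We claim that the binary logarithm of the number of good sets is at least the average number of active indices. Let $\mathcal I_0$ and $\mathcal I_1$ be the families of good subsets of $\{1,\dots,J-1\}$ when $\epsilon_J=0$ and $\epsilon_J=1$. Every member of $\mathcal I_0\cup\mathcal I_1$ is good. If $J$ is active, so is $I\cup\{J\}$ for each $I\in\mathcal I_0\cap\mathcal I_1$. So there are at least $\sqrt{|\mathcal I_0||\mathcal I_1|}$ good sets, and at least twice that number if $J$ is active. The claim follows by induction. In particular, some good set $I$ has size $J'\ge c(\beta)J$.

Draw $L=\lfloor\frac1{10}J'\log J'\rfloor$ independent vectors $\epsilon^{(l)}$ according to the rule, with uniform bits in $I$. Let $\eta\in\{0,\pm1\}^L$ have $h\ge1$ nonzero entries. For $i\in I$, condition on all the bits of index greater than $i$. By the Littlewood--Offord inequality of Erd\H os \cite{Erd}, the $i$th coordinate of $\sum_l\eta_l\sigma(\epsilon^{(l)})$ vanishes with conditional probability at most $\min(1/2,h^{-1/2})$. So the whole sum vanishes with probability at most $\min(1/2,h^{-1/2})^{J'}$.

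Put $h_0=J'/(2\log_2(2L+1))$. There are at most $2^{J'/2}$ vectors $\eta$ with $h\le h_0$. So some nontrivial relation holds with probability at most $2^{-J'/2}+3^Lh_0^{-J'/2}$, which is less than $1$ for large $J'$.
\end{proof}

A \emph{random subproduct} of a list is the ordered product of a uniformly random sublist. If some member of the list lies outside a subgroup, then so does the random subproduct with probability at least $1/2$. To see this, condition on all choices but the one for the last such member; see \cite{BCFLS}.

For a word $w$, let $w(N)$ be the subgroup generated by its values on a group $N$. We identify a translation with its vector.

\begin{prop}\label{prop-parallel}
Let $G$ be a fixed group generated by an element $t$ and a finite set $U$. Let $N$ be generated by the sets $t^lUt^{-l}$, $l\in\Z$. Let $n\to\infty$, and let $\theta:N\to\Aff(W)$ be homomorphisms, with $W$ a complex space of bounded dimension. Put $\theta_i(x)=\theta(t^{-i}xt^i)$. Assume the following.
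\begin{enumerate}
\item[(i)] $\theta_n=\alpha^{-1}\theta\alpha$ for some $\alpha\in\Aff(W)$.
\item[(ii)] For a fixed word $w$, the group $\theta(w(N))$ consists of translations and spans $W$.
\item[(iii)] There are $u\in N$ of length $o(n)$ and $\varphi\in W^*$ such that $\theta_i(u)$ fixes $\varphi$ for $1\le i\le cn$, but $\theta_0(u)$ does not. Here $0<c\le1$ is fixed.
\end{enumerate}
Then there are fixed $c',C>0$ such that, for every large fixed $J$, the following eventually holds. There are intervals $I_1,\dots,I_p$ and families $\Lambda_1,\dots,\Lambda_p$ in $w(N)\cap B(Cn)$, with $p\ge c'n/J$ and $|\Lambda_b|=\lfloor c'J\log J\rfloor$, such that the homomorphism
\[
\Phi_b:w(N)\to\C^{I_b},\qquad x\mapsto\bigl(\varphi(\theta_i(x))\bigr)_{i\in I_b},
\]
vanishes on $\Lambda_1,\dots,\Lambda_{b-1}$ and maps $\Lambda_b$ to a dissociated family. Consequently, $\delta_G(m)$ is not $O(m)$.
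\end{prop}

\begin{proof}
\emph{Step 1.} We construct a random $\tau\in w(N)$ of length $O(n)$, and a fixed $\beta>0$, such that
\begin{equation}\label{eq-escape}
\mathbb P\bigl(\varphi'(\theta_i(\tau))\ne0\bigr)\ge\beta\qquad\text{for all } 1\le i\le n\text{ and all }\varphi'\in W^*\setminus\{0\}.
\end{equation}
Represent affine maps by matrices. Let $\mathcal F$ be the space of functions on $\Aff(W)$ that are polynomials of degree at most $|w|$ in the entries of $\gamma$ and $\gamma^{-1}$. It has bounded dimension $d$, and $\Aff(W)$ acts on it by right translation.

For $j\ge1$, let $\mathcal A_j\subset\operatorname{End}\mathcal F$ be the algebra generated by the $\theta_l(U)$ with $|l|\le jn$. By (i), $\mathcal A_{j+1}$ is generated by $\mathcal A_j$ and its conjugates under $\alpha^{\pm1}$. So the sequence is constant from $j=d^2$ on, and $\mathcal A_{d^2}$ contains the image of $\theta(N)$.

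Let $f$ be a random subproduct of the elements $t^lxt^{-l}$, with $x\in U$ and $|l|\le(d^2+1)n$, listed by increasing $l$. The powers of $t$ telescope, so $|f|=O(n)$. For $1\le i\le n$, any subspace of $\mathcal F$ that is not $\theta(N)$-invariant is moved by $\theta_i(f)$ with probability at least $1/2$.

Let $f_1,\dots,f_d$ be independent copies of $f$, and let $y$ be a random subproduct of $f_d,\dots,f_1$. Suppose that $Q\in\mathcal F$ does not vanish identically on $\theta(N)$. Put $Z_0=\C Q$ and $Z_j=Z_{j-1}+\theta_i(f_j)Z_{j-1}$. With probability at least $2^{-d}$, the space $Z_d$ is $\theta(N)$-invariant. It then contains a function that is nonzero at the identity. Since $Z_d$ is spanned by the translates of $Q$ under the subproducts, $Q(\theta_i(y))\ne0$ with probability at least $4^{-d}$.

Let $\tau=w(y_1,\dots,y_h)$, where the $y_j$ are independent copies of $y$. The function $\varphi'\circ w$ belongs to $\mathcal F$ in each variable. By (ii), it is not identically zero on $\theta(N)^h$. Applying the last estimate to one variable at a time gives \eqref{eq-escape} with $\beta=4^{-dh}$.

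\emph{Step 2.} Let $I_1,\dots,I_p$ be consecutive intervals of $J$ integers in $[1,cn]$, with $p=\lfloor cn/J\rfloor$. For $\epsilon\in\{0,1\}^{I_b}$ put
\[
f_\epsilon=\prod_{l\in I_b}t^lu^{\epsilon_l}t^{-l}\quad(\text{in increasing order}),\qquad \sigma_\epsilon=f_\epsilon\tau f_\epsilon^{-1}\tau^{-1}\in w(N).
\]
Since $J|u|=o(n)$, eventually $|\sigma_\epsilon|\le Cn$, with $C$ independent of $J$. Writing a bar for the linear part, we have
\[
\varphi(\theta_i(\sigma_\epsilon))=\varphi\circ\Bigl(\prod_{l\in I_b}\bar\theta_{i-l}(u)^{\epsilon_l}-1\Bigr)\bigl(\theta_i(\tau)\bigr).
\]
By (iii), the factors with $l<i$ can be deleted. So this number vanishes when $i$ lies in a later interval. For $i\in I_b$, it depends only on the $\epsilon_l$ with $l\ge i$. Flipping $\epsilon_i$ changes it by $\pm\varphi'(\theta_i(\tau))$, where
\[
\varphi'=\varphi\circ(\bar\theta_0(u)-1)\prod_{l\in I_b,\ l>i}\bar\theta_{i-l}(u)^{\epsilon_l}\ne0.
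\]
By \eqref{eq-escape}, for each $b$ some value of $\tau$ makes at least $\beta J$ indices active on average over $\epsilon$. Lemma \ref{lem-cube} provides $\Lambda_b$.

Finally, the union of the $\Lambda_b$ is dissociated under $(\Phi_1,\dots,\Phi_p)$. Indeed, given a relation, apply $\Phi_b$ for the last family $\Lambda_b$ involved. So $\delta_G(Cn)\ge c''n\log J$, where $c''$ does not depend on $J$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-rank}}
We use the following parts of the structure theorem of Jacoboni and Kropholler.

\begin{thm}[{\cite[Theorems A and B]{JK}}]\label{thm-JK}
Every finitely generated solvable group of infinite torsion-free rank with no section $\Z\wr\Z$ has a quotient $G$ with normal subgroups $A\subset K$ such that:
\begin{enumerate}
\item $A$ is torsion-free abelian, and is the direct sum of infinitely many nontrivial normal subgroups $A_j$ of $G$ of finite rank;
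\item $K/A$ is locally finite, $K$ acts on each $A_j$ through a finite group, and $C_A(K)$ has finite rank;
\item the least dimension of an irreducible quotient of the $\Q G$-module $A_j\otimes\Q$ tends to infinity with $j$.
\end{enumerate}
\end{thm}

Suppose that $G$ has large return probability and infinite torsion-free rank. By Corollary \ref{cor-delta}, $\delta_G(m)=O(m)$. As $\delta_{\Z\wr\Z}(m)\ge cm\log m$, we may assume that $G$ is as in Theorem \ref{thm-JK}.

\subsubsection{Reduction to a cyclic quotient}
Let $V_\Q$ be an irreducible quotient of $A_j\otimes\Q$, and let $\Delta=\dim V_\Q\to\infty$. For large $j$, the locally finite group $K/A$ acts on $V_\Q$ through a finite group and without nonzero fixed vector. So $H^*(K/A,V_\Q)=0$, and hence $H^2(G/A,V_\Q)=0$. The projection $A\to V_\Q$ therefore extends to a cocycle on $G$. Thus $G$ acts affinely on $V_\Q$, and $A$ acts by translations that span it.

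Let $V$ be an irreducible quotient of $V_\Q\otimes\C$. The map $V_\Q\to V$ is injective, so Lemmas \ref{lem-desert} and \ref{lem-imprim} apply. We obtain $V=\bigoplus_{x\in X}V_x$, with summands of bounded dimension and $X$ thin.

Proposition \ref{prop-thin} gives a fixed subgroup $G_0$ of finite index and a $G_0$-orbit $X_0$. This orbit maps onto cyclic groups of unbounded order, in which the generators of $G_0$ have fixed integer representatives. These integers define a nonzero homomorphism $G_0\to\Z$. Let $N$ be its kernel. We can write $G_0=N\rtimes\langle t\rangle$, where $N$ is generated by the $t$-conjugates of a finite set $U$. We measure lengths in $G_0$ using $t$ and $U$.

The number of $N$-orbits in $X_0$ tends to infinity. The action of $G_0$ on $X_0$ is thin, because boundedly many fixed translates of $X_0$ cover $X$. There are two cases.

\subsubsection{The $N$-orbits in $X_0$ are bounded}
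Let $V'$ be an irreducible $G_0$-quotient of $\bigoplus_{x\in X_0}V_x$, which is itself a $G_0$-quotient of $V$. By Frobenius reciprocity, $\dim V'\ge\dim V/[G:G_0]$. The group $G_0$ acts affinely on $V'$ without fixed point, since $A\cap G_0$ translates it nontrivially. The irreducible $N$-constituents of $V'$ have bounded dimension. As $G_0/N$ is cyclic, Clifford's theorem gives
\[
V'=\bigoplus_{i\in\Z/n\Z}t^iW,
\]
where $W$ is $N$-irreducible of bounded dimension and $n\to\infty$. Let $\theta$ be the affine action of $N$ on the factor $W$. We check the hypotheses of Proposition \ref{prop-parallel}. Condition (i) holds, with $\alpha$ induced by $t^n$.

The group $N$ acts nontrivially on $V'$. Its fixed set is $G_0$-invariant, so it is empty by irreducibility. Hence $\theta(N)$ has no fixed point on $W$. The last nontrivial derived subgroup of $\theta(N)$ must fix a nonzero form, since otherwise $\theta(N)$ would fix its unique fixed point. By irreducibility it consists of translations, and they span $W$. So (ii) holds with a derived word $w$.

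For (iii), apply Lemma \ref{lem-desert} to $G_0$ and $V'$, with $\Delta=\dim V'$ and $u_0\in U$. We get $u\in N$ of length $o(n)$ with nontrivial linear part. Let $Z_i(r)\subset W^*$ be the space of forms fixed by $\theta_i(H_r)$, and put $Z(r)=\bigcap_{i\in\Z}Z_i(r)$. The lemma says that some $Z_i(\lfloor cn\rfloor)$ is nonzero.

The function $\dim Z(r)$ has boundedly many jumps. Each occurs at a radius that is either $o(n)$ or at least a fixed multiple of $n$. So there are $r=o(n)$ and $R=\lfloor c'n\rfloor$, with $0<c'\le c$ fixed, such that $Z(r)=Z(R)$.

Suppose that $Z_i(R-1)\subset Z(r)$ for every $i$. Then $Z(R)\ne0$. For $x\in U^{\pm1}$, the map $\theta_i(x)$ sends $Z(R)$ into $Z_i(R-1)\subset Z(R)$. So $Z(R)=W^*$ by irreducibility, and $u$ has trivial linear part. This is a contradiction.

Hence some $\varphi$ lies in $Z_i(R-1)\setminus Z(r)$. It lies in $Z_{i'}(r)$ whenever $|i'-i|\le R-1-r$, but not for all $i'$. Consider an end of the maximal interval of such indices around $i$. At the next index, some conjugate $gug^{-1}$ with $g\in B(r)$ moves $\varphi$. After shifting the indices and possibly inverting $t$, this conjugate satisfies (iii). Proposition \ref{prop-parallel} now contradicts $\delta_{G_0}(m)=O(m)$.

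\subsubsection{The $N$-orbits in $X_0$ are unbounded}
Let $n$ be their number and let $O$ be one of them. Its stabilizer is $\Gamma=N\langle t^n\rangle$, and the action of $\Gamma$ on $O$ is thin by (T1). Proposition \ref{prop-thin} gives a subgroup $\Gamma_0\subset\Gamma$ of fixed index $k$ and a surjection $\psi:\Gamma_0\to\Z/q\Z$, with $q\to\infty$, such that
\begin{equation}\label{eq-lip}
\|\psi(g)\|=O(1+|g|/n).
\end{equation}
Here $|g|$ is the length in $G_0$. The group $N\cap\Gamma_0$ has boundedly many orbits on $O$, so $\psi$ is nonzero on it. We lift $\psi$ to the integers in order to apply Proposition \ref{prop-parallel} again.

Let $\mathbb F$ be the free group on $\{t\}\cup U$, and let a tilde denote preimages in $\mathbb F$. The subgroup $\tilde\Gamma_0$ has index $kn$, so it has a Schreier basis of elements of length $O(n)$. Define $\tilde\psi:\tilde\Gamma_0\to\Z$ by taking the least residue of $\psi$ on this basis. These values are bounded, by \eqref{eq-lip}.

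If $g\in\tilde\Gamma_0$ has length $O(n)$, then so do the partial products of its expression in this basis. Their images under $\psi$ have bounded residues. Since $q\to\infty$, it follows step by step that $\tilde\psi$ equals the least residue of $\psi$ on each of them. Thus $\tilde\psi$ is bounded on elements of length $O(n)$.

Now let $g=hg'h^{-1}\in\tilde\Gamma_0$ with $h\in\mathbb F$ arbitrary. Conjugation by $\tilde\Gamma_0$ preserves $\tilde\psi$, so we may assume $|h|\le kn$. Then $|g^l|\le2kn+l|g'|$. Taking $l=1$, and then $l$ large and fixed, we find a fixed $c>0$ such that
\begin{equation}\label{eq-lift}
\tilde\psi(g)\text{ is bounded if }|g'|=O(n),\qquad \tilde\psi(g)=0\text{ if }|g'|\le cn.
\end{equation}

Inducing $\tilde\psi$ gives an affine action $\rho:\tilde\Gamma\to\Z^k\rtimes\Sym(k)$, whose reduction modulo $q$ factors through $\Gamma$. If $\rho(x)$ is a translation, its coordinates are values of $\tilde\psi$ on conjugates of $x$. The group $\rho(\tilde N)$ contains a nontrivial translation.

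For $x\in\tilde N$ put $\rho_i(x)=\rho(t^{-i}xt^i)$. Let $R=\lfloor c'n\rfloor$ with $c'>0$ small and fixed. We claim that each group
\[
P_i=\langle\rho_l(U):i\le l\le i+R\rangle
\]
is finite. Its translation subgroup has index at most $k!$, so it is generated by words of bounded length in the given generators. These are images under $\rho_i$ of elements of length at most $cn$. They are trivial by \eqref{eq-lift}.

The linear image of $\tilde\Gamma$ in $\Sym(k)$ is fixed. Decompose $\Q^k$ into irreducible summands for it. Choose a summand $W$ onto which the translations of $\rho(\tilde N)$ project nontrivially; their projections then span $W$. Let $\theta$ be the induced affine action of $\tilde N$ on $W$. Conditions (i) and (ii) hold, with $\alpha$ induced by $t^n$ and $w=x^{k!}$.

No nonzero form on $W$ is fixed by all of $\theta(\tilde N)$. Such a form would give a nonzero homomorphism $\theta(\tilde N)\to\Q$, whereas this group is generated by elements of finite order.

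On the other hand, one of the groups $\langle\theta_l(U):i\le l<i+R\rangle$ fixes a nonzero form. Otherwise each of these finite groups would have a unique fixed point. Two consecutive ones lie in the image of the finite group $P_i$, so these points would all coincide. Then $\theta(\tilde N)$ would have a fixed point, although it contains nontrivial translations.

As in the first case, shifting the indices and possibly inverting $t$ gives (iii), now with $u\in U$. The form $\varphi$ can be any nonzero element of the fixed space of a certain subgroup of $\Sym(k)$. So we may take it fixed, and integer-valued on the projection of $\Z^k$.

Apply Proposition \ref{prop-parallel} to $\mathbb F$ and $W\otimes\C$, for a fixed $J$. By \eqref{eq-lift}, each $\Phi_b(\Lambda_b)$ consists of at most $c'J\log J$ integer vectors with bounded entries. Since $q\to\infty$, they remain dissociated modulo $q$. The homomorphisms $\Phi_b\bmod q$ factor through the image of $w(\tilde N)$ in $G_0$, and $\Phi_b$ still vanishes on the earlier families. Therefore
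\[
\delta_{G_0}(Cn)\ge c''n\log J,
\]
with $C$ and $c''$ independent of $J$. For large $J$ this contradicts $\delta_{G_0}(m)=O(m)$, and Theorem \ref{thm-rank} is proved. \qed

\begin{thebibliography}{BCFLS95}

\bibitem[BCFLS95]{BCFLS} L. Babai, G. Cooperman, L. Finkelstein, E. Luks and \'A. Seress, \emph{Fast Monte Carlo algorithms for permutation groups}, J. Comput. System Sci. 50 (1995).

\bibitem[Boy81]{Boy} D. W. Boyd, \emph{Kronecker's theorem and Lehmer's problem for polynomials in several variables}, J. Number Theory 13 (1981).

\bibitem[BZ21]{BZ} J. Brieussel and T. Zheng, \emph{Speed of random walks, isoperimetry and compression of finitely generated groups}, Ann. of Math. 193 (2021).

\bibitem[CGP01]{CGP} T. Coulhon, A. Grigor'yan and C. Pittet, \emph{A geometric approach to on-diagonal heat kernel lower bounds on groups}, Ann. Inst. Fourier 51 (2001).

\bibitem[Erd45]{Erd} P. Erd\H os, \emph{On a lemma of Littlewood and Offord}, Bull. Amer. Math. Soc. 51 (1945).

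\bibitem[Ers06]{Ers} A. Erschler, \emph{Isoperimetry for wreath products of Markov chains and multiplicity of self-intersections of random walks}, Probab. Theory Related Fields 136 (2006).

\bibitem[EF22]{EF} A. Erschler and J. Frisch, \emph{Poisson boundary of group extensions}, arXiv:2206.11111.

\bibitem[EFR23]{EFR} A. Erschler, J. Frisch and M. Rychnovsky, \emph{Poisson boundary for upper-triangular groups}, arXiv:2305.13231.

\bibitem[EZ20]{EZ} A. Erschler and T. Zheng, \emph{Isoperimetric inequalities, shapes of F\o lner sets and groups with Shalom's property $H_{\mathrm{FD}}$}, Ann. Inst. Fourier 70 (2020); arXiv:1708.04730.

\bibitem[HSC93]{HSC} W. Hebisch and L. Saloff-Coste, \emph{Gaussian estimates for Markov chains and random walks on groups}, Ann. Probab. 21 (1993).

\bibitem[Jac19]{Jac} L. Jacoboni, \emph{Metabelian groups with large return probability}, Ann. Inst. Fourier 69 (2019), 2121--2167; arXiv:1611.08026.

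\bibitem[JK20]{JK} L. Jacoboni and P. Kropholler, \emph{Soluble groups with no $\Z\wr\Z$ sections}, Ann. H. Lebesgue 3 (2020); cited from arXiv:1805.11497.

\bibitem[Kes59]{Kes} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. 7 (1959).

\bibitem[KL15]{KL} P. Kropholler and K. Lorensen, \emph{Virtually torsion-free covers of minimax groups}, arXiv:1510.07583.

\bibitem[LBMB22]{LBMB} A. Le Boudec and N. Matte Bon, \emph{Some torsion-free solvable groups with few subquotients}, arXiv:2206.06689.

\bibitem[LR04]{LR} J. C. Lennox and D. J. S. Robinson, \emph{The theory of infinite soluble groups}, Oxford University Press, 2004.

\bibitem[LY11]{LY} V. F. Lev and R. Yuster, \emph{On the size of dissociated bases}, Electron. J. Combin. 18 (2011).

\bibitem[LS24]{LS} D. Lind and K. Schmidt, \emph{Divisibility of integer Laurent polynomials, homoclinic points, and lacunary independence}, arXiv:2403.20111.

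\bibitem[LSW90]{LSW} D. Lind, K. Schmidt and T. Ward, \emph{Mahler measure and entropy for commuting automorphisms of compact groups}, Invent. Math. 101 (1990).

\bibitem[PST12]{PST} J. Pach, J. Solymosi and G. Tardos, \emph{Remarks on a Ramsey theory for trees}, Combinatorica 32 (2012).

\bibitem[PSC00]{PSC00} C. Pittet and L. Saloff-Coste, \emph{On the stability of the behavior of random walks on groups}, J. Geom. Anal. 10 (2000).

\bibitem[PSC02]{PSC02} C. Pittet and L. Saloff-Coste, \emph{On random walks on wreath products}, Ann. Probab. 30 (2002).

\bibitem[PSC03a]{PSCa} C. Pittet and L. Saloff-Coste, \emph{Random walks on abelian-by-cyclic groups}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem[PSC03b]{PSC03} C. Pittet and L. Saloff-Coste, \emph{Random walks on finite rank solvable groups}, J. Eur. Math. Soc. 5 (2003), 313--342.

\bibitem[SC04]{SC04} L. Saloff-Coste, \emph{Analysis on Riemannian co-compact covers}, Surveys in Differential Geometry IX, International Press, 2004.

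\bibitem[SCZ15]{SCZ} L. Saloff-Coste and T. Zheng, \emph{Random walks on free solvable groups}, Math. Z. 279 (2015).

\bibitem[Sup76]{Sup} D. A. Suprunenko, \emph{Matrix groups}, Transl. Math. Monogr. 45, Amer. Math. Soc., 1976.

\bibitem[Tes13]{Tes} R. Tessera, \emph{Isoperimetric profile and random walks on locally compact solvable groups}, Rev. Mat. Iberoam. 29 (2013).

\bibitem[VSCC92]{VSC} N. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.

\bibitem[Weh73]{Weh} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}
\end{document}
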